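\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\Hil}{\mathsf{H}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\jj}{\mathfrak{j}}
\newcommand{\pt}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\jy}{\langle y\rangle}
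\newcommand{\hh}{\dot H^{1/2}}
\newcommand{\tp}{\tilde\varphi}
\newcommand{\lap}{\lessapprox}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\begin{document}
\title[Stable Blow-Up for Half-Wave Maps]{Stable Finite-Time Blow-Up for the Energy-Critical Half-Wave Maps Equation into Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the half-wave maps equation
\[
\pt_t u=\nu(u)\times|D|u
\]
for maps from the real line into a closed surface $\Sigma\subset\R^3$ with unit normal $\nu$. For the round sphere, this equation is completely integrable and globally well-posed in the energy space. We prove that singularities form for targets arbitrarily close to the sphere. For every prolate spheroid there is an open set of smooth data, of arbitrarily small energy and subject to no symmetry, whose solutions blow up in finite time. They concentrate a traveling solitary wave at the scale
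\[
\lambda(t)=(T-t)\,\eu^{-(1+o(1))\sqrt{|\log(T-t)|}} .
\]
The same collapse occurs near every nondegenerate stable solitary wave without internal modes, and it persists under perturbations of the target. In every genus other than one, the surfaces with such singularities contain a $C^\infty$-open and $C^2$-dense set.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}

Let $\Sigma\subset\R^3$ be a smooth, closed and connected surface with unit normal $\nu$. The half-wave maps equation with target $\Sigma$ is
\be\label{HWM}\tag{HWM$_\Sigma$}
\pt_t u=\nu(u)\times|D|u ,\qquad u:[0,T)\times\R\to\Sigma .
\ee
It is the Hamiltonian flow of
\[
E(u)=\frac12\int_\R u\cdot|D|u\,dx
\]
with respect to the area form of $\Sigma$. Its static solutions are the half-harmonic maps of \cite{DR,MS}. The energy is invariant under the scaling $u(\lambda t,\lambda x)$, so the equation is \emph{energy-critical}. We write $H^k_\bullet(\R;\Sigma)$ for the $\Sigma$-valued maps that differ from a constant by an element of $H^k$. Every datum in $H^\infty_\bullet=\bigcap_kH^k_\bullet$ has a unique maximal smooth solution; see Appendix \ref{app}.

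For the round sphere much is known. The traveling waves were classified by Lenzmann and Schikorra \cite{LS}, and a Lax pair was found by G\'erard and Lenzmann \cite{GL18}. In \cite{GL24}, the latter authors proved global existence for rational data, and soliton resolution for a dense set of them. This flow is now known to extend to a global, continuous and energy-conserving flow on the whole energy space, on the torus \cite{GL26a} and on the line \cite{GL26b}; see also Tang and Tian \cite{TT}. In particular, no energy concentrates in finite time along it.

All these global results rely on complete integrability. They leave open whether the absence of concentration is a feature of half-wave maps or of the round sphere. Critical wave maps and Schr\"odinger maps do form singularities by bubbling \cite{KST,RS,RR,MRR,Pe}. To our knowledge, no finite-time singularity has been found for half-wave maps on the line with any compact target. We show here that such singularities exist, that they are stable, and that they need no minimal amount of energy.

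\subsection*{Blow-Up for Spheroids}

\begin{thm}[Stable Blow-Up at Small Energy]\label{thm:1}
Let $\Sigma=\{u_1^2+u_2^2+u_3^2/c^2=1\}$ with $c>1$, and let $E_0>0$. There is a non-empty set of data $u_0\in H^\infty_\bullet(\R;\Sigma)$ with $E(u_0)<E_0$, open in the $H^2_\bullet$-topology, whose solutions blow up at a finite time $T$. Each of them concentrates a solitary wave as described in Theorem \ref{thm:2}, and
\[
\|\pt_xu(t)\|_{L^2}^2=\frac{1}{T-t}\,\eu^{(1+o(1))\sqrt{|\log(T-t)|}}\quad\text{as }t\to T .
\]
\end{thm}

Since $c$ can be arbitrarily close to $1$, the global theory for $\Ss^2$ does not survive small deformations of the target. Small-energy global regularity, which holds for critical wave maps \cite{Tao,Tat} and for Schr\"odinger maps into $\Ss^2$ \cite{BIKT}, also fails.

\subsection*{General Targets}
Let $P=\mathrm{Id}-\nu\otimes\nu$, $J=\nu\times{}$ and $S=d\nu$, evaluated along the map under consideration. Let $\langle\cdot,\cdot\rangle$ be the real $L^2$-pairing and put $\omega(f,g)=\langle Jf,g\rangle$. The map $Q(x-vt)$ solves \eqref{HWM} if and only if
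\[
\TT_v(Q):=P|D|Q-vJQ'=0 .
\]
The covariant linearization of $\TT_v$ at a map $U$ acts on tangent fields by
\[
\LL_U\phi=P|D|\phi-(\nu\cdot|D|U)S\phi-vJ\phi' ,\qquad \HH_U(\phi,\chi)=\langle\LL_U\phi,\chi\rangle ,
\]
and $\HH_U$ is symmetric. We identify $\R\cup\{\infty\}$ with $\T=\R/2\pi\mathbb Z$ by $\vartheta=2\arctan y$, and we set $V=\vartheta'=2/(1+y^2)$. By M\"obius invariance, $\LL_Q$ annihilates
\[
Z_1=-Q',\qquad Z_2=-yQ',\qquad Z_3=Q'/V .
\]

\begin{defn}
A solution $Q=\gamma(\vartheta)$ of $\TT_v(Q)=0$, with $|v|<1$ and $\gamma:\T\to\Sigma$ a smooth immersion, is \emph{admissible} if the following hold.
\begin{itemize}
\item[(A1)] The kernel of $\LL_Q$ in $H^{1/2}(\T)$ is spanned by $Z_1,Z_2,Z_3$. Every tangent field $\phi\in H^{1/2}(\T)$ outside this kernel with $\omega(Q',\phi)=0$ satisfies $\HH_Q(\phi,\phi)>0$.
\item[(A2)] For $\mu\in\R\setminus\{0\}$, the equation $J\LL_Q\chi=\ii\mu\chi$ has no non-zero complex tangent solution $\chi\in H^{1/2}(\R)$.
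\end{itemize}
\end{defn}

Condition (A1) says that $Q$ is a nondegenerate local minimizer of the energy at fixed momentum. Condition (A2) excludes internal modes.

\begin{thm}[Stable Collapse of Solitary Waves]\label{thm:2}
Let $Q^0$ be an admissible profile with velocity $v_0$ on a surface $\Sigma_0$, and let $\eta>0$. For every surface $\Sigma$ sufficiently close to $\Sigma_0$ in $C^\infty$, there is a non-empty set $\mathcal O\subset H^\infty_\bullet(\R;\Sigma)$, open in the $H^2_\bullet$-topology, with the following property.

If $u_0\in\mathcal O$, then the solution blows up at a time $T<\infty$. There exist a solitary wave profile $Q_*$ with velocity $v_*$, a map $u_*:\R\to\Sigma$, and $C^1$ functions $\lambda(t)>0$ and $x(t)$ such that, as $t\to T$,
\[
u(t)-\Big[Q_*\Big(\frac{\cdot-x(t)}{\lambda(t)}\Big)-Q_*(\infty)\Big]\longrightarrow u_*\quad\text{in }\hh\cap L^\infty ,
\]
\[
\lambda(t)=(T-t)\,\eu^{-(1+o(1))\sqrt{|\log(T-t)|}},\qquad \dot x(t)\to v_* .
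\]
Moreover $\|\pt_xu(t)\|_{L^2}^2\asymp1/\lambda(t)$, $E(u_0)=E(Q_*)+E(u_*)$, and
\[
\|Q_*-Q^0\|_{\hh\cap L^\infty}+|v_*-v_0|+E(u_*)<\eta .
\]
\end{thm}

Admissible profiles exist in abundance.

\begin{thm}\label{thm:3}
Suppose that $\Sigma$ is a surface of revolution near a parallel circle of radius $r$. Let $\kappa_p\ne0$ and $\kappa_m$ be the principal curvatures there, along the parallel and the meridian respectively. If $\kappa=\kappa_m/\kappa_p$ satisfies $\kappa<1$ and $\kappa\neq0$, then this circle carries an admissible profile of energy $\pi r^2$.
\end{thm}

\begin{cor}\label{cor}
Let $E_0>0$. Among the closed surfaces of any given genus other than one, those for which \eqref{HWM} has an open set of smooth blow-up solutions of energy less than $E_0$ contain a set that is open in $C^\infty$ and dense in $C^2$.
\end{cor}

\begin{remarks*}
1) Theorem \ref{thm:3} applies to every parallel of a prolate spheroid and to the inner equator of every torus of revolution. The round sphere is the borderline case $\kappa=1$, where rotations enlarge the kernel in (A1).

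2) The rate depends neither on the target nor on the velocity. It is the rate found by Rapha\"el and Rodnianski \cite{RR} for co-rotational wave maps, later sharpened by Kim \cite{Kim}. Those results, like \cite{RS,MRR,Pe}, concern equivariant solutions; see \cite{KMS} for non-equivariant perturbations of the solutions of \cite{KST}. No symmetry is imposed here.

3) We do not decide whether oblate spheroids, or $C^\infty$-generic surfaces, admit blow-up.
\end{remarks*}

\subsection*{Strategy of Proofs}
The scaling mode $Z_2$ decays only like $1/y$. A solitary wave whose width changes is therefore joined to its surroundings by a neck of the form $\log(y\pm\ii)$. This neck has a complex amplitude $\zeta$ with $\Re\zeta\approx-\dot\lambda$. In the time variable $ds=dt/\lambda$, we prove an integrated form of the law
\be\label{law}
\boxed{\ \log\frac1{|\zeta|}\,\frac{d\zeta}{ds}=-\frac{\zeta^2}{2}\ }
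\ee
which drives $\arg\zeta$ to $0$ and $\lambda$ to $0$ in finite time. It comes from two identities. The first is Cauchy's formula for the Hopf differential, a tool used for static and traveling solutions in \cite{MS,LS}. The second is the transport equation for the Hardy components of the far field, integrated along complex characteristics. A law with two real parameters appears in \cite{MRR}, and a logarithmic memory term similar to ours appears in \cite{DPW}.

As in \cite{RS,RR}, the remainder is controlled by an energy one derivative above the critical level. Those works use an explicit repulsivity property. We use only a time-averaged local decay, obtained from (A2) in the spirit of the RAGE theorem \cite{ReS}. This is what allows for general targets. The mode $Z_3$ does not decay and is controlled by the energy only up to a logarithm, so we remove it by a normal form.

\section{Preliminaries and Notation}

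We extend $\nu$ smoothly to $\R^3$ with compact support, as the gradient of the signed distance near $\Sigma$. The Hilbert transform is $\Hil$, so that $|D|=\Hil\pt_y$ and $\Pi_\pm=\frac12(1\pm\ii\Hil)$. Functions in the range of $\Pi_+$ are extended holomorphically to $\C_+$. The symbol $\nabla f$ stands for $f'$ or $|D|f$, and $\|\cdot\|_p$ is the norm of $L^p(\R)$.

A function on $\R$ is called \emph{regular} if it is a smooth function of $\vartheta\in\T$. Since $|D|_y=V|D|_\vartheta$, the function $\nabla f/V$ is regular whenever $f$ is. For $0\le\theta<\frac12$ and $r\ge1$ we put
\[
\|f\|_\EE^2=\|f\|_{\hh}^2+\|f\|_{L^2(Vdy)}^2,\qquad \|f\|_*=\|f\|_{L^3(Vdy)},
\]
\[
\|f\|_{X_\theta}=\|\jy^{-\theta}f'\|_2+|f(0)|,\qquad [f]_r^2=\frac1r\int_{r\le\jy\le2r}|f|^2dy ,
\]
and $X=X_0$. The space $\EE$ is $H^{1/2}(\T)$. It embeds into BMO, it embeds compactly into $L^p(Vdy)$ for $p<\infty$, and it contains $C_c^\infty(\R)$ as a dense subspace. We have $|f(y)|\lesssim\jy^{1/2+\theta}\|f\|_{X_\theta}$ and, by Hardy's inequality, $\|f/\jy\|_2\lesssim\|f\|_X$. The operator $\Hil$ is bounded on $L^2(\jy^{-2\theta}dy)$. We shall also use
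\begin{align}
\|[g,|D|]f\|_r&\lesssim\|g'\|_p\|f\|_q,\qquad \tfrac1r=\tfrac1p+\tfrac1q,\quad 1<p,q,r<\infty,\label{cal}\\
\|[g,\Hil]f\|_{\dot H^k}&\lesssim\|g\|_{\dot H^{k+1/2}}\|f\|_2,\qquad k=0,\tfrac12,\label{han}\\
\|gf\|_{\hh}&\le\|g\|_\infty\|f\|_{\hh}+C\|g'\|_2\|f\|_2 .\label{prod}
\end{align}
The first is Calder\'on's estimate \cite{Ca}. The second holds because the Fourier transform of $[g,\Hil]f$ at $\xi$ is bounded by $C\int_{|\eta|\ge|\xi|}|\hat g(\eta)\hat f(\xi-\eta)|d\eta$. The third follows from Gagliardo's formula and Hardy's inequality. If $g$ is regular, then $[g,\Hil]$ has a kernel of size $O(\langle x\rangle^{-1}\jy^{-1})$, and $V^{-1}[g,|D|]$ is a pseudo-differential operator of order zero on $\T$.

\subsection*{The Cubic Form}
Let $\pt_tU=\psi$ and write $D_t=P\pt_t$. For tangent fields $B_1,B_2$ and fixed $v$, we define $\CC_U$ by
\[
\frac d{dt}\HH_U(B_1,B_2)=\HH_U(D_tB_1,B_2)+\HH_U(B_1,D_tB_2)+\CC_U(\psi,B_1,B_2) .
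\]
A tangent field $B$ satisfies $\pt_tB=D_tB-(S\psi\cdot B)\nu$ and $\nu\cdot|D|B=[\nu\cdot{},|D|]B$. Hence $\CC_U$ is a finite sum of terms
\be\label{types}
\int G(U)[B_1,B_2]\ [\nu(U)\cdot{},|D|]B_3,\qquad\int G(U)[B_1,B_2,B_3,\nabla U] ,
\ee
where $(B_1,B_2,B_3)$ is a permutation of the arguments and $G$ is a smooth family of multilinear forms. These expressions define $\CC_U$ on all $\R^3$-valued fields. On tangent fields, $\CC_U$ is the second covariant derivative of $\TT_v$. It is symmetric in its last two arguments. By the Ricci identity it is fully symmetric where $\TT_v(U)=0$.

\section{Analysis of the Linearized Operator}\label{sec:lin}

Fix an admissible profile $Q^0$. On $\T$, the operator $V^{-1}\LL_Q$ is a self-adjoint classical pseudo-differential operator. In the frame $(Z_3,JZ_3)/|Z_3|$, tangent fields become complex functions, and this operator equals $|D_\vartheta|+vD_\vartheta$ up to order zero. It is elliptic because $|v|<1$.

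Every regular map satisfies $\langle\TT_v(U),y^kU'\rangle=0$ for $k=0,1,2$, by M\"obius invariance. Thus (A1) and the implicit function theorem give a smooth family of profiles
\[
Q=Q_{\alpha,v}(y)=\gamma_v(\vartheta+\alpha)
\]
satisfying (A1), for $(\alpha,v,\Sigma)$ close to $(0,v_0,\Sigma_0)$. All constants below are uniform in these parameters. Condition (A2) is used only for $Q^0$. Differentiation in $v$ gives $\LL_Q\pt_vQ=JQ'$. Therefore
\be\label{vk}
\omega(Q',\pt_vQ)\ne0 ,
\ee
since otherwise (A1) would put $\pt_vQ$ in the kernel.

Choose $g_1,g_2,g_3\in C_c^\infty(\R;\R^3)$ with $\langle Z_k,g_j\rangle=\delta_{jk}$ for $Q=Q^0$. By (A1) and G\aa rding's inequality, tangent fields satisfy
\be\label{coer}
c\|\phi\|_\EE^2\le\HH_Q(\phi,\phi)+C\Big(|\omega(Q',\phi)|^2+\sum_{j\le3}|\langle\phi,g_j\rangle|^2\Big) .
\ee

\subsection*{The Neck}
Let $p=Q(\infty)$ and write $\lim_{|y|\to\infty}y^2Q'=d\,e$ with $d>0$ and $|e|=1$. We identify $T_p\Sigma$ with $\C$ through the basis $(e,Je)$.

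\begin{lem}\label{lem:rho}
There are tangent fields $\rho_\zeta$, depending $\R$-linearly on $\zeta\in\C$, such that
\[
J\LL_Q\rho_\zeta\in-(\Re\zeta)Z_2+\R Z_1,\qquad\omega(Q',\rho_\zeta)=\langle\rho_\zeta,g_j\rangle=0\quad(j\le3),
\]
\be\label{rho}
\rho_\zeta=\frac{d\zeta}{2(1+v)}\log(y+\ii)-\frac{d\bar\zeta}{2(1-v)}\log(y-\ii)+\tilde\rho .
\ee
Here $\tilde\rho$ is continuous on $\T$, and $|\pt_z^k\Pi_+\tilde\rho|\lesssim_k|\zeta|\langle z\rangle^{-k-1}\log(2+|z|)$ on $\overline{\C}_+$ for $k\ge1$.

Choose $g_4,g_5\in C_c^\infty$ so that $\zeta\mapsto(\langle\rho_\zeta,g_4\rangle,\langle\rho_\zeta,g_5\rangle)$ is invertible. Then, for $0<\theta<\frac12$, tangent fields $\rho\in X_\theta$ and $\beta_1,\beta_2\in\R$,
\be\label{ell}
\begin{split}
\|\rho\|_{X_\theta}+|\beta_1|+|\beta_2|\lesssim_\theta{}&\|\jy^{-\theta}(J\LL_Q\rho-\beta_1Z_1-\beta_2Z_2)\|_2\\
&+|\omega(Q',\rho)|+\sum_{j\le5}|\langle\rho,g_j\rangle| .
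\end{split}
\ee
\end{lem}

\begin{proof}
Suppose that $\rho\in X_\theta$ solves $J\LL_Q\rho=\beta_1Z_1+\beta_2Z_2$ on $\R$. Since $\rho\in L^1(\T)$, ellipticity excludes derivatives of the Dirac mass at $\vartheta=\pi$. Thus, on $\T$,
\[
V^{-1}\LL_Q\rho=\Big(\beta_1+\beta_2\,\mathrm{p.v.}\tan\frac\vartheta2\Big)JZ_3+m\,\delta_\pi ,\qquad m\in T_p\Sigma .
\]
Because $JZ_3\cdot Z_k=0$ pointwise, this equation is solvable if and only if $m\in\R Je$. The solutions form a space of dimension six. By \eqref{vk}, the four orthogonality conditions remove exactly the kernel and $\beta_1$. The right-hand side is a classical conormal distribution, hence so is $\rho$. The leading singularity is found from $Z_3(\infty)=de/2$ and
\[
(|D_\vartheta|+vD_\vartheta)\log(y\pm\ii)=(1\pm v)\Big(\pi\delta_\pi\mp\frac\ii2\,\mathrm{p.v.}\tan\frac\vartheta2-\frac12\Big) .
\]
This gives \eqref{rho} with $\beta_2=-\Re\zeta$ and $m=\ii\pi d\Im\zeta$. The following singularities are of the form $(\vartheta-\pi)^k\log(\vartheta-\pi\pm\ii0)$ with $k\ge1$, which gives the bounds on $\tilde\rho$.

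For \eqref{ell}, note that $\nu\cdot|D|\rho=[\nu\cdot{},\Hil]\rho'-\Hil(\nu'\cdot\rho)$. Thus $\LL_Q\rho-(\Hil-vJ)\rho'$ is compact from $X_\theta$ to $L^2(\jy^{-2\theta}dy)$. On the latter space,
\[
(\Hil+vJ)(\Hil-vJ)=-(1-v^2P)-v[\Hil,J]
\]
is invertible modulo compact operators. So \eqref{ell} holds up to a compact term. By the first part of the proof its right-hand side vanishes only at zero, and the compact term can be dropped.
\end{proof}

\begin{lem}\label{lem:liou}
Let $Q=Q^0$ and $\mu\in\R$. Let $\chi\in\EE$ be a complex tangent field with $\omega(Q',\chi)=0$ and $\langle\chi,g_j\rangle=0$ for $j\le3$. If $J\LL_Q\chi-\ii\mu\chi=\sum c_jZ_j$ on $\R$, then $\chi=0$.
\end{lem}

\begin{proof}
It suffices to show that $\chi$ lies in the kernel. If $\mu\ne0$, then $\tilde\chi=\chi+(\ii\mu)^{-1}\sum c_jZ_j$ satisfies $\ii\mu\tilde\chi=J\LL_Q\tilde\chi\in H^{-1/2}(\R)$. As $\tilde\chi\in\hh$, we get $\tilde\chi\in H^{1/2}(\R)$. Hence $\tilde\chi=0$ by (A2).

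Let $\mu=0$, and fix a cutoff $h$ equal to $1$ near $0$. The sequences
\[
h(y/n)\quad\text{and}\quad(\log n)^{-1/2}\big(h(y/n)-h(y)\big)1_{y>0}
\]
are bounded in $\EE$. Testing $\LL_Q\chi\in\EE^*$ against $JZ_3$ times these functions gives first $c_3=0$ and then $c_2=0$. Since $C^\infty_c$ is dense in $\EE$, we obtain $\HH_Q(\chi,\bar\chi)=c_1\omega(Q',\bar\chi)=0$, and (A1) applies.
\end{proof}

\subsection*{Expansions}
Let $Q_c(x)=\gamma_v\big(\vartheta(\frac{x-c_1}{c_2})+c_3\big)$. At $c=(0,1,\alpha)$ we have $Z_j=\pt_{c_j}Q_c$, and we set $Z_{jk}=P\pt_{c_j}\pt_{c_k}Q_c$. These fields are regular, and $Z_{jk}=O(V)$ for $j,k\le2$. Differentiating $\LL_{Q_c}Z_k=0$, and using that all $Q_c$ parametrize the same curve, we find that
\be\label{alg}
\begin{gathered}
\CC_Q(Z_j,Z_k,\cdot)=-\HH_Q(Z_{jk},\cdot),\qquad JZ_j\cdot Z_k=0,\\
JZ_{jk}\cdot Z_l\ \text{ is symmetric in }j,k,l .
\end{gathered}
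\ee

\begin{lem}\label{lem:exp}
Let $U=Q+\eps$ take values in $\Sigma$, with $\|\eps\|_X\le1$.

\textup{(i)} For arbitrary fields $B_1,B_2,B_3$,
\[
|\CC_Q(B_1,B_2,B_3)|\lesssim\prod\|B_i\|_*,\qquad|(\CC_U-\CC_Q)(B_1,B_2,B_3)|\lesssim\|\eps\|_X\prod\|B_i\|_6 .
\]

\textup{(ii)} Let $B_1,B_2$ be regular tangent fields along $Q$ that vanish at infinity, and let $\hat B_i=P(U)B_i$. Regard $\CC_U(\hat B_1,\hat B_2,\cdot)$ as a tangent field by $L^2$-duality. Then
\[
\|\jy(\LL_U\hat B_1-\LL_QB_1)\|_2+\|\jy(\CC_U(\hat B_1,\hat B_2,\cdot)-\CC_Q(B_1,B_2,\cdot))\|_2\lesssim\|\eps\|_X ,
\]
\begin{align*}
\langle\TT_v(U),\hat B_1\rangle&=\langle\LL_QB_1,\eps\rangle+O(\|\eps\|_X^2),\\
\HH_U(\hat B_1,\hat B_2)&=\HH_Q(B_1,B_2)+\CC_Q(B_1,B_2,P(Q)\eps)+O(\|\eps\|_X^2) .
\end{align*}
\end{lem}

\begin{proof}
For smooth $G$ we have $\|(G(U)-G(Q))'\|_2+\|\eps\|_{L^2(Vdy)}\lesssim\|\eps\|_X$. Part (i) now follows from \eqref{types}, \eqref{cal}, H\"older's inequality, and the boundedness of $V^{-1}[\nu(Q),|D|]$ on $L^p(Vdy)$.

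For (ii), let $B$ be regular with $B(\infty)=0$, and put $h=(G(U)-G(Q))B$. Then $\|h\|_2+\|\jy h'\|_2\lesssim\|\eps\|_X$. Since $\int h'=0$, we have $y\Hil h'=\Hil(yh')$, so $\|\jy|D|h\|_2\lesssim\|\eps\|_X$ as well. Every term in the first estimate is bounded by $|\nabla h|$ for such an $h$, by $V|\eps|$, or by $|\nabla\eps|/\jy$.

The last two formulas are Taylor expansions in which $\nu(Q)\cdot\eps=O(|\eps|^2)$. We move derivatives off second-order terms and onto regular factors. The remainders are then bounded by $\int V|\eps|^2$, by $\int|\eps||\nabla\eps|/\jy$, and by $\|h\|_{H^1}^2$.
\end{proof}

\section{Modulation Analysis}

Let $u$ be a smooth solution close to a rescaled profile. By \eqref{vk} and the implicit function theorem, there are parameters $\lambda,x,\alpha,v$, depending smoothly on $t$, such that
\[
U(t,y):=u(t,x(t)+\lambda(t)y)=Q_{\alpha,v}+\eps,\qquad\omega(Q',\eps)=\langle\eps,g_j\rangle=0\quad(j\le3).
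\]
We define $\zeta(t)$ by $\langle\eps-\rho_\zeta,g_j\rangle=0$ for $j=4,5$, and we set
\[
\xi=x(t)-\int_0^tv,\qquad ds=\frac{dt}\lambda,\qquad\tau=\log\frac{\lambda(0)}\lambda ,
\]
\[
b=|\zeta|,\qquad L=\log\frac1b,\qquad\NN=b^2\eu^{\sqrt L}.
\]
The velocity field in the moving frame is
\[
\psi:=J\TT_v(U)=\nu(U)\times|D|U+vU' .
\]
We write $\psi=\sum_{j\le3}\beta_jZ_j+\phi$ with $\langle\phi,g_j\rangle=0$ for $j\le3$, and we put
\[
Y_0=\beta_1Z_1+\beta_2Z_2,\qquad N=\|\phi\|_\EE,\qquad A=b+\|\eps\|_X+\|\psi\|_2 .
\]

Let $0<b_0\ll\delta\ll1$, and let $\Sigma$ be within distance $\delta$ of $\Sigma_0$ in a fixed metric for the $C^\infty$-topology. The set $\mathcal O$ consists of the data that admit a decomposition with
\be\label{init}
\begin{gathered}
0<b<b_0,\qquad|\alpha|+|v-v_0|<b_0,\qquad|\arg\zeta|<\pi/6,\\
\|\eps-\rho_\zeta\|_X<b^{3/2}\sqrt L,\qquad\|\eps\|_{\hh\cap L^\infty}<bL^2,\qquad N+\|\psi\|_2^2<\NN/L .
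\end{gathered}
\ee
It is open in the $H^2_\bullet$-topology. In Section \ref{sec:end} we show that it is non-empty.

Until then we take $u_0\in\mathcal O$ and work on an interval $[0,t_*]$ on which the following \emph{bootstrap assumptions} hold:
\begin{itemize}
\item[(B1)] $b>0$, $|\arg\zeta|\le\pi/4$, and $b+|\alpha|+|v-v_0|+\|\eps\|_{\hh\cap L^\infty}\le\delta$.
\item[(B2)] $N\le\NN$ and $A^2\le\NN$.
\item[(B3)] $|L(t)-L(t')|\le3$ whenever $t'\le t$ and $\tau(t)-\tau(t')\le3L(t)$.
\end{itemize}
We write $f\lap g$ if $f\le C_\sigma b^{-\sigma}g$ for every $\sigma>0$, and $f=O(b^{k-})$ if $|f|\lap b^k$. Thus $\NN\lap b^2$ and $A\lap b$. The symbol $o(1)$ denotes a quantity that tends to zero with $\delta$. For instance, $L^kbA=o(\NN)$ for every $k$.

\begin{lem}\label{lem:shape}
We have $|\beta_1|\lesssim b$, $\beta_2=-\Re\zeta+O(b^{2-})$ and $|\beta_3|\lesssim L\NN$. For $0<\theta<\frac12$ and $r\ge1$,
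\be\label{shape}
\begin{gathered}
\|\eps-\rho_\zeta\|_{X_\theta}\lap b^{1+2\theta},\qquad|\eps-\rho_\zeta|\lap b^2\jy,\\
[\nabla(\eps-\rho_\zeta)]_r+[\psi-Y_0]_r\lap b^2 .
\end{gathered}
\ee
Moreover $A^2=o(\NN)$.
\end{lem}

\begin{proof}
\step1 Since $\EE\subset$ BMO, we have $[\phi]_r\lesssim N\log2r$. Also $\|\psi-Y_0\|_2\lesssim A$, so $[\psi-Y_0]_r\lesssim Ar^{-1/2}$. Taking $r=b^{-4}$ in $\psi-Y_0=\phi+\beta_3Z_3$ gives $|\beta_3|\lesssim L\NN$. Hence $[\psi-Y_0]_r\lap\min(b^2,br^{-1/2})$, and
\[
\|\jy^{-\theta}(\psi-Y_0)\|_2\lap b^{1+2\theta}.
\]

The normal part $\eps^\perp=\eps-P(Q)\eps$ satisfies $|\eps^\perp|\lesssim|\eps|^2$ and $|(\eps^\perp)'|\lesssim|\eps||\eps'|+V|\eps|^2$. Thus
\[
|\psi-J\LL_QP(Q)\eps|\lesssim|\eps||\nabla\eps|+V|\eps|^2+|\nabla\eps^\perp| .
\]
Since $|\eps|\lesssim\min(1,A\jy^{1/2})\le A^{2\theta}\jy^\theta$, the right-hand side is $O(A^{1+2\theta})$ in $L^2(\jy^{-2\theta}dy)$. We apply \eqref{ell} to $P(Q)\eps-\rho_\zeta$ and obtain the first bound in \eqref{shape}. Taking $\theta$ close to $\frac12$ gives the other bounds and the claims on $\beta_1,\beta_2$. In particular $\|\eps\|_{X_{1/4}}\lesssim b$.

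\step2 From the profile equation,
\be\label{psi}
\psi=\nu(U)\times|D|\eps+v\eps'+(\nu(U)-\nu(Q))\times|D|Q .
\ee
As $\Hil$ is an isometry of $L^2$, this gives
\[
(1-|v|)\|\eps'\|_2\le\|\psi\|_2+\|\nu(U)\cdot|D|\eps\|_2+Cb .
\]
We have $\nu(U)\cdot|D|\eps=[\nu(U)\cdot{},\Hil]\eps'+\Hil(\nu(U)\cdot\eps')$ and $\nu(U)\cdot\eps'=O(V|\eps|)$. Use \eqref{han} for $\nu(U)-\nu(Q)$ and the kernel bound for $\nu(Q)$. This shows $\|\nu(U)\cdot|D|\eps\|_2\lesssim\delta\|\eps'\|_2+b$. Hence $\|\eps\|_X\lesssim\|\psi\|_2+b$.

Let $\hat\phi=\phi+\beta_3Z_3(\infty)$. Then $\|\hat\phi\|_{\hh}\le N$ and $\|\psi-\hat\phi\|_2\lesssim b$. Let $\nu_1=\nu(p)+\nu(U)-\nu(Q)$, so that $\|\nu_1'\|_2\lesssim A$. By \eqref{psi},
\[
\|\hat\phi-\nu_1\times|D|\eps-v\eps'\|_2\lesssim b .
\]
Pairing with $\hat\phi$ and using \eqref{prod}, we get $\|\hat\phi\|_2^2\lesssim bA+\delta(N+A^2)=o(\NN)$.
\end{proof}

\subsection*{The Hopf Differential}
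Let $F=\Pi_+U'=F_Q+F_\eps$ and $\Phi=F\cdot F$, with the complex bilinear product. The function $\Phi$ lies in the Hardy space $H^1(\C_+)$. On $\R$ we have $F=\frac12(U'+\ii|D|U)$ and
\[
U_s=\psi+(\dot\xi+\dot\lambda y)U' .
\]
Therefore
\be\label{hopf}
\Phi(z)=\frac1{2\pi}\int\frac{\jj(y)}{y-z}\,dy,\qquad\jj=U'\cdot|D|U=JU'\cdot\psi=JU'\cdot U_s .
\ee
In particular $F_Q\cdot F_Q=0$. As $Q$ is regular, $F_Q(z)=O(|z|^{-2})$. Since $\int\jj=0$, we also have
\be\label{mom}
\omega(Q',\phi)=\langle J(Q)Q',\psi\rangle=O(A^2)=o(\NN).
\ee

\begin{lem}\label{lem:mod}
Let $(\dot c_1,\dot c_2,\dot c_3)=(\dot\xi,\dot\lambda,\alpha_s)$. Then
\[
|\dot c_j-\beta_j|\lesssim b^2,\qquad|\zeta_s|\lap b^2,\qquad|v_s|\lap b^3 .
\]
For $R\asymp1/b$ and $1\le M\le R$, put $z=\ii M$, $\chi_R=R^2/(y^2+R^2)$ and $K=\frac{z^2}{y-z}+z\chi_R$. Then
\be\label{hopf2}
z^2\Phi(z)=\frac1{2\pi}\int K\,J(Q)Q'\cdot U_s\,dy+O(Mb^{3-}).
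\ee
\end{lem}

\begin{proof}
We have
\be\label{epss}
\eps_s=\phi+\sum(\beta_j-\dot c_j)Z_j+(\dot\xi+\dot\lambda y)\eps'-v_s\pt_vQ .
\ee
Differentiating the orthogonality conditions and using \eqref{vk}, we get $|v_s|+|\zeta_s|\lap b^2$ and $|\dot c_j-\beta_j|\lesssim b^2+|v_s|$. It follows from \eqref{shape} that $[U_s]_r\lap b^2+b^3r$ for all $r$. For $r\ge b^{-2}$, the bound $\|\eps'\|_2\le A$ gives $[U_s]_r\lap b^2r^{1/2}$.

Put $\jj_1=\jj-J(Q)Q'\cdot U_s$. For $r\le R$ we use $\jj_1=(J(U)U'-J(Q)Q')\cdot U_s$. For $r\ge R$ we estimate the two terms separately, with $|\jj|\le|U'||\psi|$. This gives
\be\label{j1}
\frac1r\int_{r\le\jy\le2r}|\jj_1|\lap\frac{b^3}r+b^4,\qquad\int_{|y|>b^{-2}}|\jj_1|\lap b^2 .
\ee
By \eqref{shape} we have $|F(\ii R)|\lap b^2$, so that
\[
\int\chi_R\,\jj=2\pi R\Im\Phi(\ii R)=O(b^{3-}).
\]
Also $\int\chi_R|\jj_1|+\int(1-\chi_R)V|U_s|\lap b^3$. Hence $\omega(Q',U_s)=O(b^{3-})$. The derivative of $\omega(Q',\eps)=0$ reads
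\[
v_s\,\omega(Q',\pt_vQ)=\omega(Q',U_s)+O(b^{3-}),
\]
and so $|v_s|\lap b^3$.

Finally, $|K|\lesssim M$ for $|y|\le R$, and $|K|\lesssim M^2/|y|+MR^2/y^2$ for $|y|\ge R$. Thus \eqref{hopf2} follows from \eqref{hopf} and \eqref{j1}.
\end{proof}

In particular $-\dot\lambda=\Re\zeta+O(b^{2-})\asymp b$, and $\tau$ is increasing. The \emph{window} of a time $t_1\le t_*$ is
\[
I=[t_0,t_1]=\{t\in[0,t_1]:\tau(t_1)-\tau(t)\le3L(t_1)\} .
\]
By (B3), on $I$ we have $b\asymp b(t_1)$ and $\int_Ids\lesssim L/b$. The parameters $\alpha,v$ vary by $O(b^{1-})$ on $I$. For $t'\le t$ in $I$,
\be\label{geom}
|\xi(t)-\xi(t')|\lesssim\lambda(t'),\qquad t-t'+\lambda(t)/b\asymp\lambda(t')/b .
\ee

\begin{lem}\label{lem:sup}
Let $\check\eps(t,x)=\eps(t,(x-\xi)/\lambda)$. Then $\|\check\eps(t)-\check\eps(t')\|_{\hh\cap L^\infty}\lap b$ for $t,t'\in I$. Moreover $|\eps(t_1,y)|\lap b$ for $|y|\le b^{-3}$.
\end{lem}

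\begin{proof}
By \eqref{epss}, $\lambda\pt_t\check\eps$ is a rescaling of $\phi$ plus a regular field of size $O(b^2)$. This gives the bound in $\hh$.

The function $\psi-Y_0$ has BMO norm $O(L\NN)$ and $L^2$ norm $O(A)$. So its mean over any interval of length at least $cb^4$ is $O(b^{2-})$, and the same holds for $\phi$. Divide $I$ into $O(L)$ intervals on which $\lambda$ changes by a bounded factor. On each of them, the means of $\check\eps$ over fixed intervals of length comparable to $b^4\lambda$ change by $O(b^{1-})$. These means differ from $\check\eps$ by $O(Ab^2)$. This proves the bound in $L^\infty$.

If $t_0=0$, the last claim follows from \eqref{init}. Otherwise $\lambda(t_1)=b^3\lambda(t_0)$. By \eqref{geom}, the region $|y|\le b^{-3}$ at time $t_1$ then corresponds to $|y|\lesssim1$ at time $t_0$, where $|\eps|\lesssim b$.
\end{proof}

\section{The Law of the Collapse}

In this section $o(1)$ tends to zero as $b\to0$, even for fixed $\delta$.

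\begin{prop}\label{prop:law}
Let $t'\le t_1\le t_*$ with $\tau(t_1)-\tau(t')\le L(t_1)$. Then
\[
\frac1{\zeta(t_1)}-\frac1{\zeta(t')}=\frac{s(t_1)-s(t')}{2L}+o(1/b) .
\]
\end{prop}

\begin{proof}
Let $I=[t_0,t_1]$ be the window of $t_1$, and let $I'\subset I$ be defined by $\tau(t_1)-\tau(t)\le L(t_1)$. We freeze $b,L,p,e,d,v$ at their values at $t_1$. The last four differ by $O(b^{1-})$ from their values at other times in $I$. Put
\[
R=b^{-1},\qquad M=b^{-3/4},\qquad c_\pm=v\pm1,\qquad\Gamma=\frac{d^2}{2(1-v^2)} .
\]

\step1 \textbf{The far field.} Define
\[
w(t,x)=P(p)\big(\eps(t,x/\lambda)-\eps(t,\infty)\big)\in\C,\qquad w_+=\Pi_+w,\qquad w_-=\Pi_+\bar w .
\]
Let $\mathcal D=\{z:M\lesssim|z|\lesssim R,\ \Im z\gtrsim b^{1/8}|z|\}$. We claim that, for $t\in I$ and $z/\lambda\in\mathcal D$,
\begin{align}
\pt_zw_\pm&=\frac{d\zeta}{2c_\pm z}+O(b^{31/16-}/\lambda),\label{wz}\\
\pt_tw_\pm&=c_\pm\pt_zw_\pm-\frac{d\zeta}{2z}+O(b^{9/4-}/\lambda).\label{wt}
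\end{align}
We may take $\lambda=1$ at the time considered. By \eqref{shape} with $\theta$ close to $\frac12$, and by the Cauchy--Schwarz inequality,
\[
|\Pi_+(\eps-\rho_\zeta)'(z)|\lap b^2(|z|/\Im z)^{1/2}\quad\text{for }|z|\ge1 .
\]
With \eqref{rho} this gives \eqref{wz}. It also shows that the error in \eqref{wz} is $O(b^{2-})$ on the imaginary axis for $b^{-1/2}\le|z|\lesssim R$.

Next, $\pt_tw=P(p)(\psi+\dot\xi\eps'-q+q(\infty))$, where $q=\sum\dot c_jZ_j+v_s\pt_vQ$ is regular and of size $O(b)$. Thus $[\pt_tw]_r\lap b^2$ and $\|\pt_tw\|_2\lap b$, so $|\pt_tw_\pm(\ii b^{-1/2})|\lap b^2$. By \eqref{psi},
\[
\psi=\nu(p)\times|D|\eps+v(t)\eps'+n,
\]
\[
n=(\nu(U)-\nu(p))\times|D|\eps+(\nu(U)-\nu(Q))\times|D|Q .
\]
Lemma \ref{lem:sup} gives $|U-p|\lap\jy^{-1}+b$ for $|y|\lesssim b^{-3}$. Hence
\be\label{n}
[n]_r\lap b/r^2+b^3\quad(r\lesssim b^{-3}),\qquad\|n\|_2\lap b .
\ee
In the Cauchy integral of $n$, replace $1/(y-z)$ by $-1/z$ for $|y|<R$. For $1\le|z|\lesssim R$ this yields
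\be\label{cauchy}
\Big|\Pi_+n(z)+\frac1{2\pi\ii z}\int_{|y|<R}n\,dy\Big|\lap\frac{|z|}{\Im z}\,\frac b{|z|^2}+b^{5/2}.
\ee
Also $\Pi_+(q-q(\infty))=\mathrm{const}/z+O(b/|z|^2)$. It follows that
\[
\pt_tw_\pm=c_\pm\pt_zw_\pm-m_\pm(t)/z+\mathrm{error}
\]
with some $m_\pm(t)\in\C$. The error is $O(b^{19/8-})$ in $\mathcal D$ and $O(b^{2-})$ at $z=\ii b^{-1/2}$. Evaluating at the latter point gives $m_\pm=d\zeta/2+O(b^{3/2-})$. This proves \eqref{wt}.

\step2 \textbf{The Hopf differential.} Let $\lambda=1$ again and $z=\ii M$. The function $\nu(p)\cdot\eps'$ obeys the bounds \eqref{n}, because $\nu(U)\cdot\eps'=O(V|\eps|)$. Its integral over $|y|<R$ is $O(b^{2-})$, because $|U-p|+|Q-p|\lap b$ at $y=\pm R$. By \eqref{cauchy}, $\nu(p)\cdot F_\eps(z)=O(b^{5/2-})$.

For a complexified tangent vector $f=f_1e+f_2Je$, write $f^\pm=f_1\pm\ii f_2$. Then $f\cdot g=\frac12(f^+g^-+f^-g^+)$ and $F_\eps^\pm=\pt_zw_\pm$. The profile equation at order $y^{-2}$, together with $y^2Q'\to de$, gives
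\[
z^2F_Q^\pm=\tfrac d2(1\mp v)+O(M^{-1}).
\]
Using $F_Q\cdot F_Q=0$, \eqref{wz} on the imaginary axis, and \eqref{wt}, we obtain
\be\label{phiz}
\begin{split}
z^2\Phi(z)&=\tfrac d2\big(c_+\pt_zw_+-c_-\pt_zw_-\big)+z^2\pt_zw_+\pt_zw_-+O(b^{9/4-})\\
&=\tfrac d2\big(\pt_tw_+-\pt_tw_-\big)-\tfrac12\Gamma\zeta^2+O(b^{9/4-}).
\end{split}
\ee
Define
\[
\Xi(t)=\frac1{2\pi}\int K\,J(Q)Q'\cdot\eps\,dy,\qquad G(t)=\frac d2(w_+-w_-)(t,\ii M\lambda(t)) .
\]
Since $U_s=\eps_s+\alpha_sZ_3+v_s\pt_vQ$, formula \eqref{hopf2} gives $z^2\Phi(z)=\Xi_s+O(b^{9/4-})$. The motion of the point $\ii M\lambda(t)$ contributes $-\Gamma\zeta\tau_s+O(b^{9/4-})$ to $G_s$. Thus \eqref{phiz} becomes
\be\label{Xi}
\Xi_s=G_s+\Gamma\zeta\tau_s-\tfrac12\Gamma\zeta^2+O(b^{9/4-}).
\ee

To evaluate $\Xi$, we may replace $\eps$ by $\rho_\zeta$, with an error $O(Mb^{2-})$. We have $JQ'=d\,Je/y^2+O(|y|^{-3})$ and
\[
\frac K{y^2}=-\frac{M^2}{y(y^2+M^2)}+\ii\Big(\frac M{y^2+M^2}-\frac M{y^2+R^2}\Big).
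\]
For $|y|\ge1$, \eqref{rho} gives
\[
Je\cdot\rho_\zeta=\frac d{1-v^2}\big(\Im\zeta\,\log|y|+\pi\Re\zeta\,1_{y<0}\big)+\mathrm{const}+O(b|y|^{-1/2}),
\]
with a constant of size $O(b)$. Hence
\be\label{Xi2}
\Xi=\Gamma\zeta\log M+O(b).
\ee

\step3 \textbf{Characteristics.} For $t_0\le t'\le t\le t_1$ let
\[
z_\pm(t')=(c_\pm+\ii b^{1/8})(t-t')+\ii M\lambda(t).
\]
By \eqref{geom}, $z_\pm(t')/\lambda(t')\in\mathcal D$. From \eqref{wz} and \eqref{wt},
\[
\frac d{dt'}w_\pm(t',z_\pm(t'))=-\frac{d\zeta(t')}{2z_\pm}+O\Big(\frac{b^{9/8}}{|z_\pm|}\Big)+O\Big(\frac{b^{33/16-}}{\lambda(t')}\Big).
\]
Since $1/c_+-1/c_-=2/(1-v^2)$, integration gives
\be\label{G}
G(t)=-\Gamma\int_{t_0}^t\frac{\zeta(t')\,dt'}{t-t'+M\lambda(t)}+\Gamma\zeta(t_0)\log\big(t-t_0+M\lambda(t)\big)+G_0(t)+O(b).
\ee
Here the logarithm comes from $\rho_{\zeta(t_0)}$. Up to a constant, $G_0(t)$ is a linear combination of the components of $\Pi_+(\eps-\rho_\zeta)(t_0)$ at the points $z_\pm(t_0)/\lambda(t_0)$.

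We claim that $G_0$ varies by $o(bL)$ on $I'$. If $t_0>0$, these points move in $\mathcal D$ along curves of length $O(b)$ as $t$ ranges over $I'$, and the bound in Step 1 applies. If $t_0=0$, they lie in a disk of radius $O(R)$. By \eqref{init} the variation is then at most $C\|\eps-\rho_\zeta\|_XR^{1/2}\lesssim b\sqrt L$.

Extend $\zeta$ by the constant $\zeta(t_0)$ to $t'<t_0$. By Lemma \ref{lem:mod},
\[
|\zeta(t')-\zeta(t)|\lesssim_\sigma\min\big(b,\ b^{2-\sigma}(t-t')/\lambda(t)\big)
\]
for every $\sigma>0$. Therefore
\be\label{near}
\int_{-\infty}^t\Big(\frac1{t-t'+M\lambda(t)}-\frac1{t-t'+R\lambda(t)}\Big)\zeta(t')\,dt'=\zeta(t)\log\frac RM+o(bL).
\ee
Also $\log(t-t_0+R\lambda(t))=\log(R\lambda(t_0))+O(1)$. We integrate \eqref{Xi} and insert \eqref{Xi2}, \eqref{G} and \eqref{near}. For $t\in I'$, the result is
\be\label{main}
L\zeta(t)+\frac12\int_{t_0}^t\zeta^2\,ds+\mathcal M(t)=\mathrm{const}+o(bL),
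\ee
where
\[
\mathcal M(t)=\int_{t_0}^t\Big(\frac1{t-t'+R\lambda(t)}-\dot\tau(t')\Big)\zeta(t')\,dt' .
\]

\step4 \textbf{The memory term.} Let $t^-\le t^+$ be in $I'$. By \eqref{geom}, the times $t'<t^-$ contribute to $\mathcal M(t^+)-\mathcal M(t^-)$ at most
\[
C\int_{t_0}^{t^-}\frac{b^2\lambda(t^-)}{\lambda(t')^2}\,dt'\lesssim b .
\]
The times $t'\in[t^-,t^+]$ contribute at most $Cb(\tau(t^+)-\tau(t^-))$. So \eqref{main} implies that $\zeta$, and hence $\dot\lambda$, changes by $o(b)$ on any part of $I'$ where $\tau$ increases by at most $\sqrt L$.

Consequently, if $t'\in I'$ and $\tau(t^+)-\tau(t')\ge\sqrt L$, then
\[
t^+-t'+R\lambda(t^+)=(1+o(1))\frac{\lambda(t')}{|\dot\lambda(t')|}=\frac{1+o(1)}{\dot\tau(t')} .
\]
Inserting this in the definition of $\mathcal M$, we get $\mathcal M(t^+)-\mathcal M(t^-)=o(bL)$. By \eqref{main}, there is a function $\tilde\zeta=\zeta+o(b)$ on $I'$ with $\tilde\zeta_s=-\zeta^2/2L$. Hence $(1/\tilde\zeta)_s=(1+o(1))/2L$. The proposition follows, since $\int_{I'}ds\lesssim L/b$.
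\end{proof}

\section{Control of the Remainder}

\subsection*{Local Decay}
Let
\[
\Aa_Uf=\nu(U)\times|D|f+vf'+(d\nu(U)f)\times|D|U .
\]
On tangent fields along $Q$ we have $\Aa_Q=J\LL_Q$. Differentiating $\psi$ gives
\[
\psi_s=\Aa_U\psi+v_sU'+\dot\lambda\psi+(\dot\xi+\dot\lambda y)\psi' .
\]
For fixed $h\in C_c^\infty(\R;\R^3)$ we have $\langle(\Aa_U-\Aa_Q)\psi,h\rangle=O(A^2)$. Hence
\be\label{weak}
\frac d{ds}\langle\phi,h\rangle=\langle\Aa_Q\phi,h\rangle-\sum_j(\beta_j)_s\langle Z_j,h\rangle+o(\NN).
\ee
The choice $h=g_j$ shows that $|(\beta_j)_s|\lesssim\NN$.

\begin{lem}\label{lem:rage}
On every interval of $s$-length $b^{-1/2}$ in a window, the mean value of $\|\phi\|_*^2$ is $o(\NN^2)$.
\end{lem}

\begin{proof}
Suppose that this fails along a sequence of surfaces, solutions and intervals, with $\delta_n\to0$. The lengths $S_n$ of the intervals tend to infinity, and the profiles tend to $Q^0$. Let $\phi_n$ equal $\phi/\NN$ on the $n$-th interval, with $\NN$ frozen at the endpoint, and let $\phi_n=0$ elsewhere. For $\ell,\ell'$ in the complexified dual $\EE^*$, consider
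\[
\lim_{n\to\infty}\frac1{S_n}\int\ell(\phi_n(s+a))\,\overline{\ell'(\phi_n(s))}\,ds=\int\eu^{\ii a\mu}\,dm_{\ell\ell'}(\mu).
\]
By \eqref{weak}, the functions $\ell(\phi_n)$ are uniformly Lipschitz on their intervals for a dense set of $\ell$. So, along a subsequence, these limits exist and are continuous in $a$. The measures $m_{\ell\ell'}$ are given by Bochner's theorem.

Let $(\ell_i)$ be an orthonormal basis of $\EE^*$. The measure $m=\sum m_{\ell_i\ell_i}$ is finite, since $\phi_n$ is bounded in $\EE$. Thus $dm_{\ell\ell'}=T_\mu(\ell,\ell')\,dm$, where $T_\mu$ is a nonnegative Hermitian form of trace one for $m$-almost every $\mu$.

Define $\chi\in\EE$ by $\ell(\chi)=T_\mu(\ell,\ell')$. For almost every $\mu$, the field $\chi$ inherits the linear relations that $\phi_n$ satisfies asymptotically, tested on a countable dense family. These relations are the following.
\begin{itemize}
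\item $\langle\chi,g_j\rangle=0$ for $j\le3$, and $\omega(Q',\chi)=0$ by \eqref{mom}.
\item $\chi$ is tangent, since $\int V|\nu(Q)\cdot\phi|\lesssim\int V|\eps||\psi|\lesssim A^2$.
\item $\langle\Aa_Q\chi-\ii\mu\chi,h\rangle=0$ whenever $h$ annihilates all $Z_j$, by \eqref{weak}.
\end{itemize}
Lemma \ref{lem:liou} gives $\chi=0$ for every $\ell'$. Hence $T_\mu=0$, which forces $m=0$. So the mean of $|\ell(\phi_n)|^2$ tends to zero for each $\ell$. As $\EE$ embeds compactly into $L^3(Vdy)$, the mean of $\|\phi_n\|_*^2$ tends to zero. This is a contradiction.
\end{proof}

\subsection*{The Energy Estimate}

\begin{prop}\label{prop:energy}
We have $N=o(\NN)$ on $[0,t_*]$.
\end{prop}

\begin{proof}
We work with the unscaled map $u(t,x+\int_0^tv)$ and with the family $Q_c$ at $c=(\xi,\lambda,\alpha)$. In these variables $\psi$ is the time derivative of the map, and $\beta_3$ is replaced by $\beta_3/\lambda$. The functionals below are homogeneous of degree $-2$ under scaling. We may therefore assume that $\lambda=1$ and $\xi=0$ at the time at which we estimate them or their derivatives. Then $|\dot\beta_j|\lesssim\NN$ and
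\[
D_t\psi=J\LL_U\psi+\dot vU' .
\]
With sums over $j,k\le2$, put
\[
Y^1_0=\sum\dot\beta_jZ_j,\qquad W_0=\sum\beta_j\beta_kZ_{jk},\qquad W^1_0=\sum\dot\beta_j\beta_kZ_{jk},\qquad Y_3=\sum\beta_jZ_{j3}.
\]
Let $Y,Y^1,W,W^1$ be the images of $Y_0,Y^1_0,W_0,W_0^1$ under $P(U)$. We set
\[
\tp=\psi-Y,\qquad\phi^\flat=P(Q)\tp,\qquad\phi^\natural=\tp-\beta_3Z_3=\phi+Y_0-Y .
\]
We have $\|Y_0-Y\|_{H^1}\lesssim bA$, $\|\tp\|_2\lesssim A$ and $\|\tp\|_\EE\lesssim L\NN$. Interpolation, and the bound $|\tp-\phi^\flat|\lesssim|\eps|^{1/3}|\tp|$, give
\be\label{tp}
\|\tp\|_6\lap b^{5/3},\qquad\|\tp-\phi^\flat\|_*\lap b^{7/3},\qquad\|\phi^\natural\|_*\le\|\phi\|_*+o(\NN).
\ee
Lemma \ref{lem:exp} gives $\|\jy\LL_UY\|_2\lesssim bA$. The main functional is
\[
\mathcal F=\HH_U(\psi,\psi)-\HH_U(Y,Y)+2\omega(W,\tp).
\]

\step1 \textbf{Coercivity.} We claim that
\be\label{Fcoer}
cN^2-o(\NN^2)\le\mathcal F\le CN^2+o(\NN^2).
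\ee
First,
\[
\mathcal F-\HH_U(\tp,\tp)=2\langle\LL_UY,\tp\rangle+2\omega(W,\tp)=O(bAL\NN)=o(\NN^2).
\]
Next, $\tp=\hat\phi+\beta_3(Z_3-Z_3(\infty))+(Y_0-Y)$, with $\hat\phi$ as in Lemma \ref{lem:shape}. This gives $\|\tp\|_4^2\lesssim A\NN$. For smooth $G$, it also shows by \eqref{prod} that $f=(G(U)-G(Q))\tp$ satisfies
\[
\|f\|_\EE\lesssim\delta N+A^2+AL\NN=o(\NN),\qquad\|f\|_{L^1(Vdy)}\lesssim AL\NN .
\]
Write $\tp=\beta_3Z_3+\phi^\natural$. We use the second bound on $f$ against $\beta_3Z_3$ and the first against $\phi^\natural$. This shows that every first-order pairing of $f$ with $\tp$, with regular coefficients, is $o(\NN^2)$. It applies to $f=\tp-\phi^\flat$ and to $f=(J(U)-J(Q))\tp$.

The potential terms of $\HH_U$ and $\HH_Q$ differ by $O(A\|\tp\|_4^2)=o(\NN^2)$. Hence
\[
\HH_U(\tp,\tp)=\HH_Q(\phi^\flat,\phi^\flat)+o(\NN^2).
\]
Finally, $\|\phi^\flat-\beta_3Z_3-\phi\|_\EE=o(\NN)$ and $Z_3$ lies in the kernel. So \eqref{Fcoer} follows from \eqref{coer} and \eqref{mom}.

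\step2 \textbf{The derivative of $\mathcal F$.} We write $\equiv$ for equality up to
\[
O(b\NN\|\phi\|_*)+o(b\NN^2).
\]
Errors of size $O(b^{5+1/3-})$ or $O(b^2AL\NN)$ are of this type. Recall that $D_t(PB)=P\pt_tB-(\nu\cdot B)S\psi$ for any field $B$. By Lemma \ref{lem:mod},
\[
\begin{aligned}
D_tY&=Y^1+W+\RR_1, &\|\RR_1\|_2&\lesssim bL\NN,\\
D_tW&=2W^1+\RR_2, &\|\jy\RR_2\|_2&\lesssim b^2A .
\end{aligned}
\]
The terms $\HH_U(\RR_1,Y)$, $\omega(W,\RR_1)$ and $\omega(\RR_2,\tp)$ are $O(b^2AL\NN)$. We also have $\pt_v\HH_U(f,f)=-\omega(f',f)$ and, by translation invariance, $\HH_U(U',\psi)=-\omega(\psi',\psi)$. Hence $\dot{\mathcal F}\equiv T_1+T_2+T_3+T_4$, where
\begin{align*}
T_1&=2\CC_U(Y,Y,\tp)+2\HH_U(W,\tp),\\
T_2&=2\CC_U(\tp,Y,\tp)+\CC_U(Y,\tp,\tp)+\CC_U(\tp,\tp,\tp),\\
T_3&=4\omega(W^1,\tp)-2\HH_U(Y^1,Y)-2\omega(W,Y^1),\\
T_4&=\dot v\,\big[-3\omega(\psi',\psi)+\omega(Y',Y)+2\omega(W,U')\big].
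\end{align*}

By \eqref{alg} and Lemma \ref{lem:exp}(ii), $T_1=O(b^2AL\NN)\equiv0$.

In $T_4$, each of the three $\omega$-terms equals $\omega(Y_0',Y_0)+O(b^{3-})$. For the last one this follows from \eqref{alg} and $Z_{j1}=-PZ_j'$. As $|\dot v|\lap b^3$, we get $T_4\equiv0$.

By Lemma \ref{lem:exp}(i) and \eqref{tp}, $T_2\equiv3\CC_Q(Y_0,\phi^\flat,\phi^\flat)$. Insert $\phi^\flat=\beta_3Z_3+P(Q)\phi^\natural$. By \eqref{alg} we have $\CC_Q(Y_0,Z_3,\cdot)=-\HH_Q(Y_3,\cdot)$, which vanishes on $Z_3$. Therefore
\[
T_2\equiv-6\beta_3\langle\LL_QY_3,\tp\rangle .
\]

For $T_3$, the two expansions in Lemma \ref{lem:exp}(ii) and \eqref{alg} give
\[
\HH_U(Y^1,Y)=-\langle\TT_v(U),W^1\rangle+O(b\NN A^2)\equiv-\omega(W^1,\psi).
\]
By the symmetry in \eqref{alg}, $\omega(W^1,Y)-\omega(W,Y^1)=O(b^3\NN)$. Thus
\[
T_3\equiv6\omega(W^1,\tp)\equiv6\beta_3\,\omega(W_0^1,Z_3)=6\beta_3\,\omega(Y_3,Y_0^1).
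\]
Altogether,
\be\label{Fdot}
\dot{\mathcal F}\equiv-6\beta_3\,\mathcal B(Y_3),\qquad\mathcal B(f):=\langle\LL_Qf,\tp\rangle-\omega(f,Y_0^1).
\ee

\step3 \textbf{Removal of $\beta_3$.} Write $Y_0=a_0Z_3$ and $Z_{33}=a_1Z_3+a_2JZ_3$ with regular scalar functions $a_i$. Then $a_0=O(b/\jy)$ and
\[
Y_3=a_0Z_{33}=a_1(\infty)Y_0+hZ_3+kJZ_3,
\]
where $h=(a_1-a_1(\infty))a_0=O(bV)$ and $k=a_2a_0$. Note that $\mathcal B(Y_0)=0$. Define
\[
\mathcal G=\beta_3\,\omega(P(U)hZ_3,\tp)-\frac12\int k|\tp|^2\,dy .
\]
Since $\int|\tp|^2\jy^{-1}dy\lap b^4$, we have $\mathcal G=O(b^{5-})$. The terms in which the time derivative falls on $P(U)hZ_3$ or on $k$ are $O(b^{6-})$. Because $JZ_3\cdot Z_3=0$, we have $\dot\beta_3\,\omega(P(U)hZ_3,\tp)\equiv0$. It remains to insert
\[
D_t\tp=J\LL_U\tp-Y^1+\RR_3,\qquad\|\RR_3\|_2\lesssim bA .
\]
The contribution of $\RR_3$ is $O(b^2AL\NN)$. By Lemma \ref{lem:exp}(ii), the first term of $\mathcal G$ then contributes $\beta_3\mathcal B(hZ_3)$. For the second term, observe that
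\[
\int k\,\tp\cdot J\LL_U\tp=\frac12\langle\tp,[kJ,|D|]\tp\rangle-\frac v2\int k'|\tp|^2-\int k(\nu\cdot|D|U)\,\tp\cdot JS\tp=:\mathfrak q_U(\tp).
\]
The form $\mathfrak q_Q$ is bounded by $Cb\|\cdot\|_*^2$. Since $\|(k(J(U)-J(Q)))'\|_{3/2}\lesssim bA$, estimate \eqref{cal} and H\"older's inequality give
\[
|\mathfrak q_U(\tp)-\mathfrak q_Q(\tp)|\lesssim bA\|\tp\|_6^2 .
\]
Using \eqref{tp} and $\LL_QZ_3=0$, we find
\[
\mathfrak q_U(\tp)\equiv\mathfrak q_Q(\phi^\flat)\equiv\beta_3\int kZ_3\cdot J\LL_Q\phi^\flat=-\beta_3\langle\LL_Q(kJZ_3),\tp\rangle .
\]
Similarly,
\[
\int k\,\tp\cdot Y^1\equiv\beta_3\int kZ_3\cdot Y_0^1=-\beta_3\,\omega(kJZ_3,Y^1_0).
\]
So the second term of $\mathcal G$ contributes $\beta_3\mathcal B(kJZ_3)$. Hence $\dot{\mathcal G}\equiv\beta_3\mathcal B(Y_3)$, and \eqref{Fdot} gives $\frac d{dt}(\mathcal F+6\mathcal G)\equiv0$.

\step4 \textbf{Conclusion.} We restore the scale and integrate over the window of $t_1$. With \eqref{Fcoer}, this gives
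\[
N(t_1)^2\lesssim\frac{\lambda(t_1)^2}{\lambda(t_0)^2}N(t_0)^2+o(\NN^2)+\int_I\frac{\lambda(t_1)^2}{\lambda^2}\,b\NN\big(\|\phi\|_*+o(\NN)\big)\,ds .
\]
The first term is $o(\NN^2)$. Indeed, either $\lambda(t_1)=b^3\lambda(t_0)$, or $t_0=0$ and \eqref{init} applies. The weight $b\lambda(t_1)^2/\lambda^2$ has a bounded integral over $I$, and it changes by a bounded factor on intervals of $s$-length $b^{-1/2}$. By Lemma \ref{lem:rage}, the integral is $o(\NN^2)$. One incomplete interval contributes $O(b^{1/2}\NN^2)$.
\end{proof}

\section{Blow-Up}\label{sec:end}

\subsection*{Proof of Theorem \ref{thm:2}}
\step1 \textbf{The set $\mathcal O$ is non-empty.} Let $\zeta=b>0$ be small, $R=1/b$ and $Q=Q_{0,v_0}$. Set
\[
\chi=\frac{db}{2(1+v_0)}\log\Big(1+\frac y{\ii R}\Big)-\frac{db}{2(1-v_0)}\log\Big(1-\frac y{\ii R}\Big)\in T_p\Sigma .
\]
Let $u_0$ be the nearest point projection of $Q+\rho_b-\chi$ onto $\Sigma$. By Lemma \ref{lem:rho}, $\rho_b-\chi$ is $O(bL)$ in $L^\infty$ and belongs to $\R^3+H^\infty$. Thus $u_0\in H^\infty_\bullet$ and $\|u_0-Q\|_{\hh\cap L^\infty}\lesssim bL$. Since $\|\chi'\|_2\lesssim b^{3/2}$, we have $\|u_0-Q-\rho_b\|_X\lesssim b^{3/2}$.

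Up to quadratic terms, $J\TT_{v_0}(u_0)$ equals $J\LL_Q\rho_b-J\LL_QP(Q)\chi$. We have $|\nabla\chi|\lesssim b/(R+|y|)$ and $|\chi|\lesssim b\log(1+|y|/R)$. The quadratic terms and their derivatives are estimated by Lemma \ref{lem:rho}, with logarithmic losses from $\Hil$. This gives
\[
\big|\pt_y^k\big(J\TT_{v_0}(u_0)-J\LL_Q\rho_b\big)\big|\lesssim b^2L^C\jy^{-k}\langle y/R\rangle^{-3/4},\qquad k=0,1 .
\]
So this difference is $O(b^2L^C)$ in $\EE$ and $O(b^{3/2}L^C)$ in $L^2$. The conditions that define the parameters hold up to $O(b^2L^C)$. Correcting the parameters by this amount preserves the above bounds. Since $L^C\ll\eu^{\sqrt L}$, condition \eqref{init} holds for small $b$.

\step2 \textbf{Closing the bootstrap.} By \eqref{init}, (B1)--(B3) hold for small times. Suppose that they hold on $[0,t_*]$. Lemma \ref{lem:shape} and Proposition \ref{prop:energy} improve (B2), provided that $\delta$ is small.

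Let $t'\le t$ with $\Delta\tau=\tau(t)-\tau(t')\le L(t)$. The solution of $(1/Z)_s=1/2L$, with $L$ frozen, satisfies $(\log|Z|)_s=-\Re Z/2L$ and $\Im(1/Z)=\mathrm{const}$. Since $\tau_s=(1+o(1))\Re\zeta$, Proposition \ref{prop:law} gives
\be\label{iter}
\begin{gathered}
L(t)=L(t')+\frac{\Delta\tau}{2L(t)}+o(1),\\
\sin\arg\zeta(t)=\eu^{-\Delta\tau/2L(t)}\sin\arg\zeta(t')+o(1).
\end{gathered}
\ee
Here $o(1)\to0$ as $b\to0$. The first relation improves the constant $3$ in (B3) to $\frac32+o(1)$. The second gives $|\sin\arg\zeta|\le\frac12+o(1)$.

Iterating the first relation yields $L^2\ge(L(0)^2+\tau)/4$. By Lemmas \ref{lem:mod} and \ref{lem:sup}, the quantities $\alpha$, $v$ and $\check\eps\in\hh\cap L^\infty$ change by $O(b^{1/2})$ while $\tau$ increases by one. These changes are summable, and their sum tends to zero with $b_0$. This improves (B1). Hence (B1)--(B3) hold on the whole maximal interval of existence $[0,T)$.

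\step3 \textbf{The singularity.} By \eqref{iter} we have $L^2\lesssim L(0)^2+\tau$. Since $dt\asymp\lambda(0)\eu^{-\tau+L}d\tau$, it follows that $T<\infty$. If $\tau$ stayed bounded, then so would $\|\pt_xu\|_2+\|\pt_tu+v\pt_xu\|_{\hh}$, contradicting Lemma \ref{lem:lwp}. Therefore $\tau\to\infty$ and $b\to0$.

Now \eqref{iter} gives $L^2=(1+o(1))\tau$, and so
\[
T-t=\int_{\tau(t)}^\infty\frac{\lambda\,d\tau}{|\dot\lambda|}=\lambda(t)\,\eu^{(1+o(1))\sqrt{\tau(t)}} .
\]
This is the asserted rate. By the summability in Step 2, $(\alpha,v)$ converges to some $(\alpha_*,v_*)$, and $\check\eps$ converges in $\hh\cap L^\infty$. Also $\dot\xi\to0$, so $\dot x\to v_*$. This gives the decomposition, with $Q_*=Q_{\alpha_*,v_*}$ and the stated smallness.

The rescaled profile tends weakly to zero in $\hh$, so conservation of energy gives $E(u_0)=E(Q_*)+E(u_*)$. Finally, $\lambda\|\pt_xu\|_2^2=\|U'\|_2^2\asymp1$. \hfill$\qed$

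\section{Surfaces of Revolution}

\subsection*{Proof of Theorem \ref{thm:3}}
The equation is invariant under dilations of $\Sigma$, so we may take $r=1$. Identify $\R^3$ with $\C\times\R$. Let
\[
B=\eu^{\ii\vartheta}=\frac{1+\ii y}{1-\ii y},\qquad Q=(B,0).
\]
Then $B'=\ii VB$ and $|D|B=VB$. Write $\nu(Q)=(\kappa_pB,-v)$, so that $\kappa_p^2=1-v^2$ and $|v|<1$. The tangent frame is $e_1=(\ii B,0)$, $e_2=Je_1=(vB,\kappa_p)$. We get $P|D|Q=vVe_2=vJQ'$. Thus $Q$ is a profile with velocity $v$ and energy $\pi$.

\step1 For $\phi=fe_1+\sigma e_2$, put $W=B(v\sigma+\ii f)$ and $G=\Pi_-W$. We have $\nu\cdot|D|Q=\kappa_pV$ and
\[
-v\langle J\phi',\phi\rangle=2v\int\sigma'f-v^2\int V(f^2+\sigma^2),
\]
\[
\|W\|_{\hh}^2=2\|G\|_{\hh}^2+\int V(v^2\sigma^2+f^2)-2v\int\sigma'f .
\]
Adding the terms of $\HH_Q$, we obtain
\be\label{bog}
\HH_Q(\phi,\phi)=2\|G\|_{\hh}^2+(1-v^2)\langle(|D|-\kappa V)\sigma,\sigma\rangle .
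\ee
In terms of Fourier coefficients on $\T$, this equals
\[
4\pi\sum_{n\ge2}(n-1)|v\hat\sigma_{-n}+\ii\hat f_{-n}|^2+2\pi(1-v^2)\sum_{n\in\mathbb Z}(|n|-\kappa)|\hat\sigma_n|^2 .
\]
The constraint $\omega(Q',\phi)=0$ means $\hat\sigma_0=0$. For $\kappa<1$ and $\kappa\ne0$, the kernel is given by $\sigma=0$ and $f\in\mathrm{span}\{1,\cos\vartheta,\sin\vartheta\}$, and (A1) holds.

\step2 To check (A2) we conjugate by $B$, as in the gauge transform of \cite{LS}. Let $k=\bar B|D|G$, which lies in the range of $\Pi_-$. By \eqref{bog}, the equation $\pt_t\phi=J\LL_Q\phi$ reads
\be\label{lin}
\sigma_t=2\Im k,\qquad f_t=-2v\Re k-(1-v^2)(|D|-\kappa V)\sigma .
\ee
Hence $G_t=-2\ii v|D|G-\ii(1-v^2)\Pi_-(B(|D|-\kappa V)\sigma)$. We differentiate once more. The functions $B$ and $BV$ are bounded and holomorphic in $\C_+$, so $\bar k$ does not contribute. Also $B|D|k=(|D|+V)|D|G$. Thus
\[
G_{tt}+2\ii v|D|G_t+(1-v^2)\big(|D|^2G+(1-\kappa)\Pi_-(V|D|G)\big)=0 .
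\]
Let $\phi=\Re(\eu^{\ii\mu t}\chi)$, with $\chi$ as in (A2). Then $G=\eu^{\ii\mu t}G_1+\eu^{-\ii\mu t}G_2$. By ellipticity each $G_i$ lies in $H^\infty$. After changing the sign of $\mu$ if necessary, it is a null vector of the Hermitian form
\[
\mathfrak a(G,G)=(1-v^2)\Big(\|G\|_{\dot H^{3/2}}^2+(1-\kappa)\int V\big||D|G\big|^2\Big)-2v\mu\|G\|_{\dot H^1}^2-\mu^2\|G\|_{\hh}^2
\]
on the range of $\Pi_-$.

Let $\Lambda_aG=a^{-1/2}G(a\,\cdot)$ and $\mathfrak a_a=\mathfrak a(\Lambda_a\cdot,\Lambda_a\cdot)$. Both $\mathfrak a(G_i,\Lambda_a^{-1}G_i)$ and $\mathfrak a_a(G_i,\Lambda_a^{-1}G_i)$ vanish. We subtract, divide by $a-1$, and let $a\to1$. This gives
\[
(1-v^2)\Big(\|G_i\|_{\dot H^{3/2}}^2-(1-\kappa)\int yV'\big||D|G_i\big|^2\Big)+\mu^2\|G_i\|_{\hh}^2=0 .
\]
Since $yV'\le0$ and $\kappa<1$, we get $G=0$. Then \eqref{lin} gives $\sigma_t=0$. As $\mu\ne0$, this forces $\sigma=0$, and in turn $f=0$. This proves (A2). \hfill$\qed$

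\subsection*{Proof of Theorem \ref{thm:1}}
On the spheroid, the parallel of radius $r\in(0,1]$ has
\[
\kappa=\frac1{1+(c^2-1)r^2}\in(0,1).
\]
Choose $r$ with $\pi r^2<E_0$, and apply Theorems \ref{thm:3} and \ref{thm:2} with $\eta$ small. \hfill$\qed$

\subsection*{Proof of Corollary \ref{cor}}
By the Poincar\'e--Hopf theorem, a closed surface of genus other than one has an umbilic point. Near this point it is the graph of a function $f(w)=k|w|^2/2+O(|w|^3)$. Let $h$ be a cutoff equal to $1$ near $0$, let $a>0$ be small, and choose $k'\ne0$ with $|k'-k|\le a$. Replace $f$ by
\[
f+h(w/a)\big(k'|w|^2/2-f\big).
\]
This changes the surface by $O(a)$ in $C^2$. The new surface contains a cap of a paraboloid, whose parallel of radius $r$ has $\kappa=1/(1+k'^2r^2)\in(0,1)$. For small $r$, Theorem \ref{thm:3} gives an admissible profile of energy less than $E_0$. Theorem \ref{thm:2} then applies to a $C^\infty$-neighborhood of the new surface. \hfill$\qed$

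\appendix
\section{Local Well-Posedness}\label{app}

\begin{lem}\label{lem:lwp}
For $u_0\in H^\infty_\bullet(\R;\Sigma)$, equation \eqref{HWM} has a unique maximal solution $u\in C([0,T);H^\infty_\bullet)$, and $E(u)$ is conserved. Suppose that $T<\infty$, and let $v(t)$ be any function with $\sup|v|<1$. Then $\|\pt_xu\|_2+\|\pt_tu+v\pt_xu\|_{\hh}$ is unbounded.
\end{lem}

\begin{proof}
We use the scheme of \cite[Appendix D]{GL24} in the form
\[
\pt_tu^{n+1}=\nu(u^n)\times|D|u^{n+1}.
\]
The matrix $\nu\times{}$ is skew-symmetric, so the leading term in each energy estimate is a commutator. It is controlled by Calder\'on's bound $\|[g,|D|]\|_{L^2\to L^2}\lesssim\|g'\|_\infty$. The remaining terms are controlled by the estimates of Kato--Ponce \cite{KP} and of Moser. As in \cite{GL24}, the iterates are bounded in $H^k_\bullet$ for $k\ge2$, and their differences are summable in $L^2$. The $L^2$ estimate also gives uniqueness. The limit satisfies
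\be\label{Hk}
\frac d{dt}\|u-u_0(\infty)\|_{H^k}^2\lesssim_k\big(\|\pt_xu\|_\infty+\||D|u\|_\infty\big)\|u-u_0(\infty)\|_{H^k}^2 .
\ee
Since $\nu(u)\cdot\pt_tu=0$, the solution stays on $\Sigma$. Since $\pt_tu\cdot|D|u=0$, the energy is conserved.

Let $\psi=\pt_tu+v\pt_xu$. Then
\[
|D|u=-J\psi+vJ\pt_xu+\big([\nu\cdot{},\Hil]\pt_xu\big)\nu .
\]
By \eqref{han} and \eqref{prod},
\[
(1-|v|)\|\pt_xu\|_{\hh}\lesssim\|\psi\|_{\hh}+\|\pt_xu\|_2^2 .
\]
If the quantity in the lemma is bounded, then $\pt_xu$ is bounded in $H^{1/2}$. The Brezis--Gallou\"et inequality \cite{BG} then gives
\[
\|\pt_xu\|_\infty+\||D|u\|_\infty\lesssim\log(2+\|\pt_xu\|_{H^1}).
\]
By \eqref{Hk}, all $H^k$ norms stay bounded up to $T$, and the solution extends beyond $T$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BIKT} I. Bejenaru, A. D. Ionescu, C. E. Kenig and D. Tataru, \emph{Global Schr\"odinger maps in dimensions $d\ge2$: small data in the critical Sobolev spaces}, Ann. of Math. 173 (2011).
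\bibitem{BG} H. Brezis and T. Gallou\"et, \emph{Nonlinear Schr\"odinger evolution equations}, Nonlinear Anal. 4 (1980).
\bibitem{Ca} A. P. Calder\'on, \emph{Commutators of singular integral operators}, Proc. Nat. Acad. Sci. USA 53 (1965).
\bibitem{DR} F. Da Lio and T. Rivi\`ere, \emph{Three-term commutator estimates and the regularity of $\frac12$-harmonic maps into spheres}, Anal. PDE 4 (2011).
\bibitem{DPW} J. D\'avila, M. del Pino and J. Wei, \emph{Singularity formation for the two-dimensional harmonic map flow into $S^2$}, Invent. Math. 219 (2020).
\bibitem{GL18} P. G\'erard and E. Lenzmann, \emph{A Lax pair structure for the half-wave maps equation}, Lett. Math. Phys. 108 (2018).
\bibitem{GL24} P. G\'erard and E. Lenzmann, \emph{Global well-posedness and soliton resolution for the half-wave maps equation with rational data}, arXiv:2412.03351.
\bibitem{GL26a} P. G\'erard and E. Lenzmann, \emph{The half-wave maps equation on $\mathbb T$: global well-posedness in $H^{1/2}$ and almost periodicity}, arXiv:2602.20895.
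\bibitem{GL26b} P. G\'erard and E. Lenzmann, \emph{The half-wave maps equation on the real line: global well-posedness in energy space and soliton resolution}, arXiv:2612.31120.
\bibitem{KP} T. Kato and G. Ponce, \emph{Commutator estimates and the Euler and Navier--Stokes equations}, Comm. Pure Appl. Math. 41 (1988).
\bibitem{Kim} K. Kim, \emph{Sharp universal rate for stable blow-up of corotational wave maps}, arXiv:2202.11150.
\bibitem{KMS} J. Krieger, S. Miao and W. Schlag, \emph{A stability theory beyond the co-rotational setting for critical wave maps blow up}, arXiv:2009.08843.
\bibitem{KST} J. Krieger, W. Schlag and D. Tataru, \emph{Renormalization and blow up for charge one equivariant critical wave maps}, Invent. Math. 171 (2008).
\bibitem{LS} E. Lenzmann and A. Schikorra, \emph{On energy-critical half-wave maps into $\mathbb S^2$}, Invent. Math. 213 (2018).
\bibitem{MRR} F. Merle, P. Rapha\"el and I. Rodnianski, \emph{Blowup dynamics for smooth data equivariant solutions to the critical Schr\"odinger map problem}, Invent. Math. 193 (2013).
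\bibitem{MS} V. Millot and Y. Sire, \emph{On a fractional Ginzburg--Landau equation and $1/2$-harmonic maps into spheres}, Arch. Ration. Mech. Anal. 215 (2015).
\bibitem{Pe} G. Perelman, \emph{Blow up dynamics for equivariant critical Schr\"odinger maps}, Comm. Math. Phys. 330 (2014).
\bibitem{RR} P. Rapha\"el and I. Rodnianski, \emph{Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang--Mills problems}, Publ. Math. IH\'ES 115 (2012).
\bibitem{ReS} M. Reed and B. Simon, \emph{Methods of Modern Mathematical Physics III: Scattering Theory}, Academic Press, 1979.
\bibitem{RS} I. Rodnianski and J. Sterbenz, \emph{On the formation of singularities in the critical $O(3)$ $\sigma$-model}, Ann. of Math. 172 (2010).
\bibitem{TT} F. Tang and S.-F. Tian, \emph{Sharp well-posedness and soliton resolution for the half-wave maps equation in $H^{1/2}_\bullet$}, arXiv:2610.36676.
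\bibitem{Tao} T. Tao, \emph{Global regularity of wave maps II. Small energy in two dimensions}, Comm. Math. Phys. 224 (2001).
\bibitem{Tat} D. Tataru, \emph{Rough solutions for the wave maps equation}, Amer. J. Math. 127 (2005).
\end{thebibliography}

\end{document}
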